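\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}

\title{Super-expanders in Banach spaces of type 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a family of bounded degree graphs that is an expander with respect to every uniformly convex Banach space and yet embeds coarsely into a reflexive Banach space of type~$2$. Hence expansion with respect to all Banach spaces of non-trivial type is strictly stronger than super-expansion.
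\end{abstract}

\maketitle

\section{Results}

Banach-space expansion comes in two strong forms. A family of graphs may be an expander with respect to all super-reflexive spaces, or with respect to the larger class of all spaces of non-trivial type. Both kinds have been called super-expanders; we reserve the name for the first. We prove that the two notions differ, and that the difference is already visible in spaces of the best possible type.

\begin{thm}\label{main}
There exist a family $(G_n)$ of finite graphs of bounded degree and a Banach space $X$ of type $2$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(G_n)$ is an expander with respect to every super-reflexive Banach space;
\item $(G_n)$ embeds coarsely into $X$.
\end{enumerate}
The space $X$ is an $\ell^2$-sum of finite-dimensional spaces.
\end{thm}

One cannot also ask $X$ to have cotype $2$, since it would then be isomorphic to a Hilbert space by Kwapie\'n's theorem.

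\begin{cor}\label{cor}
A super-expander need not be an expander with respect to all Banach spaces of non-trivial type. Moreover, there is a metric space of bounded geometry that embeds coarsely into a reflexive Banach space of type $2$ but into no super-reflexive Banach space.
\end{cor}

Non-trivial type implies finite cotype. So Theorem~\ref{main} also gives a negative answer to the question of Pisier and Mendel--Naor \cite{Pisier,MN} whether every expander is an expander with respect to all spaces of finite cotype; see \cite{Braga,Pol} for recent discussions of it.

\subsection*{Super-expanders}
Kasparov and Yu \cite{KY} deduced the coarse Novikov conjecture from coarse embeddability into a uniformly convex space, which led them to ask for expanders obstructing all such embeddings. V.~Lafforgue \cite{Laf1} found the first examples and then showed \cite{Laf2} that they are expanders with respect to all spaces of non-trivial type. The same is true of the examples of Liao \cite{Liao} and of the warped cones that Sawicki \cite{Saw} associates with groups having Lafforgue's Banach property~(T); see also \cite{dLV,FNvL}. The combinatorial construction of Mendel and Naor \cite{MN} also has a version for spaces of non-trivial type.

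For real groups, rigidity with respect to uniformly convex spaces \cite{Opp,dLdlS} has recently been followed by strong property (T) of $\mathrm{SL}_3(\R)$ with respect to spaces of non-trivial type \cite{Yao}. Theorem~\ref{main} shows that for graphs such an improvement is not automatic. In particular, our family does not coarsely contain any expander with respect to all spaces of non-trivial type.

\subsection*{Previous work}
Non-reflexive spaces of type $2$ were constructed by James \cite{James} and later by Pisier and Xu \cite{PX}. Kalton \cite{Kalton2} proved that they do not embed coarsely into reflexive spaces. His obstruction uses graphs of infinite degree, and necessarily so, because every space of bounded geometry embeds coarsely into a reflexive space \cite{BG}. Another non-linear distinction between non-trivial type and super-reflexivity is the recent theorem that non-trivial Markov type forces super-reflexivity \cite{OAI}. For Hadamard space targets, expanders of different strengths were exhibited in \cite{MN2}. We know of no earlier example separating the two forms of super-expansion.

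\subsection*{Methods and outline of the paper}
We subdivide the edges of an expander and glue the vertices of the subdivision together in large generic blocks. The Poincar\'e inequality of the resulting graph is carried by paths that go straight along the subdivided edges, whereas a random walk of bounded length almost never goes straight. For super-reflexive targets this does not matter: by the non-linear spectral calculus of \cite{MN}, a high power of the walk is a good expander. We build a space of type $2$ in which it does matter. There, the endpoints of every non-straight path of bounded length are close, while distant vertices stay apart. Iterating this step with suitable parameters gives the theorem.

Several ingredients are borrowed. The alternation of graph powers with degree reduction comes from \cite{RVW,MN}. Our spaces are modelled on those of Pisier and Xu \cite{PX}, with step functions on the line replaced by piecewise solutions of a linear recursion on a locally tree-like network. These solutions are variants of the radial kernels on trees of \cite{Haa,PS}, and the distinction between straight and other paths is suggested by counting quasimorphisms \cite{Brooks}.

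Sections~\ref{sec:exp} and~\ref{sec:type} collect the definitions and tools. Section~\ref{sec:proof} reduces the theorem to a single step, Proposition~\ref{step}, and then proves that step. The core of the argument is in Sections~\ref{sec:interp} and~\ref{sec:type2}.

\section{Expanders}\label{sec:exp}

Graphs are finite and connected and carry the path metric. For a map $f$ from a finite set $G$ to a Banach space $Y$, put
\[\Var f=\frac1{(\#G)^2}\sum_{v,w\in G}\|f(v)-f(w)\|^2 .\]
If $G$ is a graph, let $\gamma(G,Y)$ be the least $\gamma\geq0$ such that every $f\colon G\to Y$ satisfies
\[\Var f\leq\frac{\gamma}{\#G}\sum_{v\sim w}\|f(v)-f(w)\|^2,\]
where the sum runs over the edges.

\begin{defi}
A family $(G_n)$ of graphs with bounded degrees and unbounded cardinalities is \emph{an expander with respect to $Y$} if $\sup_n\gamma(G_n,Y)<\infty$. It \emph{embeds coarsely} into $Y$ if there are uniformly Lipschitz maps $\Phi_n\colon G_n\to Y$ such that $\|\Phi_n(v)-\Phi_n(w)\|\to\infty$ as $d(v,w)\to\infty$, uniformly in $n$.
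\end{defi}

As observed by Gromov, these two properties exclude each other. We rely on the following two results.

\begin{fact}[Lafforgue \cite{Laf2}]\label{laf}
There is a family $\cK$ of graphs that is an expander with respect to every Banach space of non-trivial type.
\end{fact}

We fix such a family and a bound $d$ on its degrees.

\begin{fact}[Mendel--Naor {\cite[Theorem 1.8]{MN}}]\label{mc}
Every super-reflexive space $Y$ has \emph{finite metric Markov cotype}. That is, there are $C\geq1$ and $\theta\in(0,1]$ with the following property. For every integer $t\geq1$, every symmetric stochastic matrix $A$ on a finite set $\Omega$ and every $f\colon\Omega\to Y$, there is $g\colon\Omega\to Y$ such that
\begin{multline*}
\sum_p\|f(p)-g(p)\|^2+t^\theta\sum_{p,q}A(p,q)\|g(p)-g(q)\|^2\\
\leq\frac Ct\sum_{k=0}^{t-1}\sum_{p,q}A^k(p,q)\|f(p)-f(q)\|^2 .
\end{multline*}
\end{fact}

Call $Y$ \emph{tame} if it has non-trivial type and finite metric Markov cotype. Super-reflexive spaces are tame.

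\begin{lem}\label{basic}
The Cartesian product of graphs satisfies $\gamma(G\times K,Y)\leq2\gamma(G,Y)+2\gamma(K,Y)$. If $\Omega$ arises from a graph $H$ with degrees at most $\Delta$ by subdividing every edge into $\ell$ edges, then $\gamma(\Omega,Y)\leq C_\Delta\ell^2(1+\gamma(H,Y))$.
\end{lem}
\begin{proof}
For the first claim, change one coordinate at a time.

For the second, let $\cE$ be the sum of $\|f(p)-f(q)\|^2$ over the edges of $\Omega$, and let $\bar p\in H$ be a vertex nearest to $p\in\Omega$. By the Cauchy--Schwarz inequality, $\sum_p\|f(p)-f(\bar p)\|^2\leq\ell^2\cE$, and the energy of $f|_H$ over the edges of $H$ is at most $\ell\cE$. Every fibre of $p\mapsto\bar p$ has at most $\Delta\ell$ elements, and $\#\Omega$ is comparable to $\ell\,\#H$. Hence, up to a factor depending on $\Delta$, the variance $\Var f$ is at most $\ell^2\cE/\#\Omega+\gamma(H,Y)\ell\cE/\#H$.
\end{proof}

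\section{Type}\label{sec:type}

Throughout, $(\sigma_k)$ are independent uniform signs. A quasi-norm $[\,\cdot\,]$ has \emph{type $2$ with constant $C$} if $\Ex[\sum_k\sigma_kx_k]^2\leq C^2\sum_k[x_k]^2$ for all finite families $(x_k)$. This property passes to $\ell^2$-sums with the same constant.

By the Khintchine--Kahane inequality, all moments of a Rademacher sum in a Hilbert space $E$ are comparable. In particular, functions $f_k\colon V\to E$ on a finite set satisfy
\begin{equation}\label{khin}
\Big(\Ex\Big\|\sum_k\sigma_kf_k\Big\|_{16}^2\Big)^{1/2}\leq C\Big(\sum_{x\in V}\Big(\sum_k\|f_k(x)\|^2\Big)^8\Big)^{1/16}\leq C\Big(\sum_k\|f_k\|_{16}^2\Big)^{1/2},
\end{equation}
where $\|\cdot\|_{16}$ is the norm of $\ell^{16}(V;E)$ and $C$ is absolute.

The next lemma is a special case of a theorem of Kalton \cite{Kalton1}. We give the proof to make the uniformity clear.

\begin{lem}\label{kalton}
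A quasi-norm of type $2$ is equivalent to a norm, with constants depending only on its type $2$ constant and on the constant in its quasi-triangle inequality.
\end{lem}
\begin{proof}
By the Aoki--Rolewicz theorem, we may assume that $[\,\cdot\,]^r$ is subadditive for some $r\in(0,1]$. Let $a_m=\sup\{[x_1+\dots+x_m]:[x_k]\leq1\}$. For any $2m$ vectors in the unit ball there are signs, at most $m$ of them negative, for which the signed sum has quasi-norm at most $C\sqrt{2m}$. Thus $a_{2m}^r\leq(2a_m)^r+(C\sqrt{2m})^r$, and $a_m/m$ stays bounded along the powers of two. Hence convex combinations of the unit ball with dyadic coefficients are bounded, and by continuity so are all convex combinations. The gauge of the convex hull is the required norm.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

The graphs are obtained by iterating the following operation.

\begin{prop}\label{step}
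For every $\eps\in(0,1)$ there is an integer $\ell\geq1/\eps$, and for every integer $t\geq2$ there is a number $\rho=\rho(\eps,t)$, with the following property. For every graph $G$ with degrees at most $d+1$, there are a graph $G'$ with degrees at most $d+1$ and $\#G'\geq2\,\#G$, a map $\pi\colon G'\to G$, and a map $f$ from $G'$ to a finite-dimensional normed space $X'$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for every tame $Y$ there are $C_Y,\theta>0$, depending only on $Y$, such that with $\gamma_0=\ell^2(1+\gamma(G,Y))$ we have
\[\gamma(G',Y)\leq C_Y\,t\,\gamma_0,\qquad\text{and}\qquad\gamma(G',Y)\leq C_Y\ \text{ if }\ C_Y\gamma_0\leq t^\theta;\]
\item $\pi$ is $t$-Lipschitz, and $d(v,w)\leq\rho\,(d(\pi v,\pi w)+1)$ for all $v,w\in G'$;
\item $f$ is $\eps$-Lipschitz, and $\|f(v)-f(w)\|\geq1$ whenever $d(v,w)\geq\rho$;
\item the type $2$ constant of $X'$ is bounded by an absolute constant.
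\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
Define inductively $\eps_i=4^{-i}/(t_1\cdots t_{i-1})$, let $\ell_i$ be the integer that the proposition attaches to $\eps_i$, and put $t_i=\ell_i^{\,i}$. For $n\geq1$, let $G_{n,n}$ be a single vertex. For $i=n,\dots,1$, let $G_{n,i-1}=(G_{n,i})'$ be obtained with the parameters $\eps_i,t_i$, and let $f_{n,i}\colon G_{n,i-1}\to X_{n,i}$ be the accompanying map. Put $G_n=G_{n,0}$, so that $\#G_n\geq2^n$.

Let $Y$ be tame. There is $i_0$ such that $C_Y\ell_i^2(1+C_Y)\leq t_i^\theta$ for all $i>i_0$. By (a) and downward induction, $\gamma(G_{n,i},Y)\leq C_Y$ for $i_0\leq i\leq n$. The first inequality in (a), applied at most $i_0$ times, then bounds $\gamma(G_n,Y)$ independently of $n$. This proves (i).

Let $X$ be the $\ell^2$-sum of all the spaces $X_{n,i}$. It is reflexive, and it has type $2$ by (d). Let $\pi_{n,i}\colon G_n\to G_{n,i-1}$ be the composition of the maps $\pi$, and set
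\[\Phi_n=\bigoplus_{i=1}^n2^if_{n,i}\circ\pi_{n,i}.\]
The $i$-th summand is $2^{-i}$-Lipschitz, so $\Phi_n$ is $1$-Lipschitz. By (b), for every $i$ there is $D_i$, independent of $n\geq i$, such that $d(v,w)\geq D_i$ implies $d(\pi_{n,i}v,\pi_{n,i}w)\geq\rho(\eps_i,t_i)$. Take $D_i$ larger than the diameters of $G_1,\dots,G_{i-1}$. By (c), for every $n$ the inequality $d(v,w)\geq D_i$ then implies $\|\Phi_n(v)-\Phi_n(w)\|\geq2^i$. This proves (ii).

For the corollary, take the coarse disjoint union of the graphs $G_n$ and translate the images of the maps $\Phi_n$ far apart.
\end{proof}

It remains to prove Proposition~\ref{step}. Fix $G$ and integers $\ell,t\geq2$; the value of $\ell$ will be chosen in Section~\ref{sec:waves}. We also use a large integer $n_0$ that depends only on $d,\ell,t$. It will be specified in Section~\ref{sec:type2}.

\subsection{Construction of graphs}\label{sec:constr}

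Take a large graph $K\in\cK$, let $H=G\times K$, and let $\Omega$ be obtained by subdividing every edge of $H$ into $\ell$ edges. We call the vertices of $H$ \emph{hubs} and the vertices of $\Omega$ \emph{ports}. Sending a port to the $G$-coordinate of a nearest hub defines a $1$-Lipschitz map $\pi_0\colon\Omega\to G$, whose fibres have at least $\#K$ elements.

Let $\alpha=\pi/(2\ell)$, where $\pi$ denotes the usual constant. To the port $p$ that lies on the subdivided edge $hh'$ at distance $i$ from $h$, attach the unit vector
\[u_p=\cos(i\alpha)\,\delta_h+\sin(i\alpha)\,\delta_{h'}\in\ell^2(H).\]
Then
\begin{equation}\label{angles}
0\leq\langle u_p,u_q\rangle\leq\cos\alpha\quad\text{for }p\neq q,\qquad\langle u_p,u_q\rangle=\cos\alpha\quad\text{for }p\sim q.
\end{equation}

Suppose that $\Omega$ is partitioned into \emph{blocks}, and let $N\subseteq\Omega$. The \emph{clusters} of $N$ are the classes of the smallest equivalence relation on hubs that identifies $h$ and $h'$ whenever $u_p(h)u_p(h')\neq0$ for some $p\in N$. Let $\Gamma(N)$ be the bipartite multigraph whose \emph{nodes} are the blocks and the clusters, and whose edges are the ports $p\in N$. The edge $p$ joins the block of $p$ to the cluster containing the support of $u_p$. We call $N$ \emph{tree-like} if $\Gamma(N)$ is a forest.

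\begin{lem}\label{blocks}
If $\#K$ is large enough in terms of $d,\ell,t,n_0$, then the fibres of $\pi_0$ can be partitioned into blocks with sizes in $[t^3,2t^3)$ so that every set of at most $n_0$ ports is tree-like.
\end{lem}
\begin{proof}
We use the switching argument of Erd\H os and Sachs \cite{ES}. Call two ports \emph{close} if their distance in $\Omega$ is at most $(n_0+2)\ell$. A \emph{circuit} of length $k$ is a cyclic sequence of distinct ports $p_1,q_1,\dots,p_k,q_k$ in which $p_i$ is close to $q_i$, and $q_i$ shares a block with $p_{i+1}$. If $\#N\leq n_0$, then a cycle in $\Gamma(N)$ gives a circuit with $2k\leq n_0$.

Among all partitions with the required block sizes, choose one that maximises the least length $k$ of a circuit and, subject to this, minimises the number of circuits of length $k$. Suppose that $2k\leq n_0$, and let $p$ lie on a shortest circuit. Join two ports if they are close or share a block. This auxiliary graph has degree bounded in terms of $d,\ell,t,n_0$. So the fibre of $p$ contains a port $p'$ at auxiliary distance greater than $n_0+2$ from $p$. Exchange $p$ and $p'$ between their blocks.

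Consider a circuit of length at most $k$ for the new partition. If it contained exactly one of $p,p'$, then deleting the block link at that port would leave an old auxiliary path that is too short for the choice of $p'$. If it contained both, then deleting their two block links would leave two old paths. By the choice of $p'$, one of them joins $p$ to another port of its old block, and so closes up to an old circuit of length less than $k$. This is also impossible. Hence every new circuit of length at most $k$ is an old circuit avoiding $p$, which contradicts the choice of the partition.
\end{proof}

Fix such a $K$, depending only on $d,\ell,t$, and such a partition. Let $V$ be the set of blocks. An \emph{admissible path} is a sequence $\kappa=(p_1,q_1,\dots,p_k,q_k)$ with $1\leq k\leq t$, in which $p_i\sim q_i$ in $\Omega$, and $q_i,p_{i+1}$ are \emph{distinct} ports of the same block. It joins the block of $p_1$ to the block of $q_k$. In a tree-like set containing it, $\kappa$ is a non-backtracking walk in a forest, and hence a simple path.

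Let $Q$ be the symmetric stochastic matrix on $\Omega$ that gives weight $1/(2d+1)$ to each edge and has the remaining mass on the diagonal. Let $\Pi$ be the operator of averaging over blocks, and put $A=\Pi Q\Pi$.

Consider the following random trajectory. Draw $k\in\{0,\dots,t-1\}$ and $q_0\in\Omega$ uniformly. For $i=1,\dots,k$, draw $p_i$ uniformly from the block of $q_{i-1}$, and then draw $q_i$ from $Q(p_i,\cdot)$. The trajectory starts in the block of $q_0$ and ends in the block of $q_k$. Call it \emph{bad} if $q_i=p_j$ for some $1\leq i<j\leq k$. Given the starting block, this has probability at most $t^2/t^3=1/t$. The law of $(p_1,q_1,\dots,p_k,q_k)$ and badness are invariant under reversal, so the same bound holds given the final block.

Let $\omega(x,y)$ be the probability that the trajectory is not bad, starts in the block $x$ and ends in the block $y$. Then $\omega$ is symmetric and $\sum_y\omega(x,y)\leq2/\#V$. If $x\neq y$ and $\omega(x,y)>0$, then deleting the steps with $p_i=q_i$ shows that $x$ and $y$ are joined by an admissible path. In particular, the number of such $y$ for a given $x$ is bounded in terms of $d$ and $t$.

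Choose $K'\in\cK$ with at least twice that many vertices. The graph $G'$ has vertex set $V\times K'$. Each \emph{cloud} $\{x\}\times K'$ is a copy of $K'$, and the clouds of distinct blocks $x,y$ are joined by $\lceil\omega(x,y)\,\#G'/4\rceil$ edges. At most $\#K'$ such external edges meet a cloud, so we can choose them pairwise disjoint. Thus $G'$ has degrees at most $d+1$, and clearly $\#G'\geq2\,\#G$. Let $\pi$ send the cloud of $x$ to $\pi_0(x)$.

\begin{proof}[Proof of \textup{(b)}]
An admissible path moves $\pi_0$ by at most $t$, so $\pi$ is $t$-Lipschitz. Trajectories with $k=1$ are never bad, so the blocks of adjacent ports have equal or adjacent clouds. Two ports $p,q$ are at distance at most $\ell\,(d(\pi_0p,\pi_0q)+\#K+1)$ in $\Omega$, and clouds have diameter less than $\#K'$. This shows that $G'$ is connected and gives the second inequality.
\end{proof}

\subsection{Poincar\'e inequalities}

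\begin{proof}[Proof of \textup{(a)}]
In this proof, constants implied by $\lesssim$ depend only on $Y$ and on the fixed family $\cK$. By Fact~\ref{laf} and Lemma~\ref{basic}, $\gamma(\Omega,Y)\lesssim\gamma_0$.

Let $f\colon V\to Y$, regarded also as a function on $\Omega$ that is constant on blocks. Write $\Var_\Omega f$ for its variance on $\Omega$, and put
\[\cE(f)=\sum_{x,y}\omega(x,y)\|f(x)-f(y)\|^2 .\]
Using only the trajectories with $k=1$, we get
\begin{equation}\label{crude}
\Var_\Omega f\lesssim t\,\gamma_0\,\cE(f).
\end{equation}

Next apply Fact~\ref{mc} to $f$ and $A$, obtaining $g$. By convexity, $\Pi g$ is at least as close to $f=\Pi f$ in $\ell^2(\Omega;Y)$ as $g$ is, and
\[\sum_{p,q}Q(p,q)\|\Pi g(p)-\Pi g(q)\|^2\leq\sum_{p,q}A(p,q)\|g(p)-g(q)\|^2 .\]
The Poincar\'e inequality of $\Omega$, applied to $\Pi g$, therefore gives
\[\Var_\Omega f\lesssim(1+\gamma_0t^{-\theta})\,\Ex\|f(q_0)-f(q_k)\|^2 .\]
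For every $c\in Y$, the bad trajectories contribute at most $\frac4t\cdot\frac1{\#\Omega}\sum_p\|f(p)-c\|^2$ to the last expectation. Averaging over the values $c=f(q)$, we obtain
\[\Var_\Omega f\lesssim(1+\gamma_0t^{-\theta})\Big(\cE(f)+\frac4t\Var_\Omega f\Big).\]
If $C_Y\gamma_0\leq t^\theta$, then $t\geq C_Y$. For $C_Y$ large enough the last term is absorbed, and
\begin{equation}\label{fine}
\Var_\Omega f\lesssim\cE(f).
\end{equation}
Since block sizes differ by a factor of at most $2$, inequalities \eqref{crude} and \eqref{fine} also hold for the variance on $V$.

Finally, let $\varphi\colon G'\to Y$, let $\cE'$ be the sum of $\|\varphi(v)-\varphi(w)\|^2$ over the edges of $G'$, and let $f(x)$ be the mean of $\varphi$ on the cloud of $x$. The Poincar\'e inequality of $K'$ gives
\[\sum_{(x,a)\in G'}\|\varphi(x,a)-f(x)\|^2\lesssim\cE' .\]
The external edges are disjoint, so summing the triangle inequality over them gives $\cE(f)\lesssim\cE'/\#G'$. Also $\Var\varphi\lesssim\Var f+\cE'/\#G'$. Together with \eqref{crude} and \eqref{fine}, this proves (a).
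\end{proof}

\subsection{Waves}\label{sec:waves}

From now on, constants implied by $\lesssim$ are absolute. Let $R=t^4\ell^2$, and let $E=\R^R$ with the Euclidean norm. Let $S$ be the truncated shift, given by $Se_i=e_{i+1}$ for $i<R$ and $Se_R=0$. Put $\xi=R^{-1/2}\sum_ie_i$. Thus
\[\|S\|\leq1,\qquad S^R=0,\qquad\|\xi\|=1,\qquad\|\xi-S\xi\|=R^{-1/2}.\]

The set $\Sigma$ of \emph{states} consists of the blocks, the hubs, and two symbols $p^+,p^-$ for each port $p$. We think of $p^+$ as the edge $p$ directed towards its block, and of $p^-$ as the same edge directed towards its hubs. The states \emph{attached} to $p$ are $p^\pm$, the block of $p$, and the hubs $h$ with $u_p(h)\neq0$.

A \emph{field} is a map $F\colon\Sigma\to E$, and $\|F\|_\infty=\max_s\|F(s)\|$. Its \emph{source} $\mu=DF\colon\Sigma\to E$ is defined by
\begin{equation}\label{system}
\begin{aligned}
F(x)&=\mu(x)+\sum_{p\in x}F(p^+),\\
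F(p^-)&=\mu(p^-)+S\big(F(x)-F(p^+)\big)\qquad(p\in x),\\
F(h)&=\mu(h)+\sum_pu_p(h)F(p^-),\\
F(p^+)&=\mu(p^+)+\frac1{\cos\alpha}\Big(\sum_hu_p(h)F(h)-F(p^-)\Big).
\end{aligned}
\end{equation}
Substituting the first and third equations into the other two gives a non-backtracking recursion:
\begin{itemize}[label={--},leftmargin=8mm]
\item a signal at $q^+$ passes to $p^-$, for every other port $p$ of the same block, and is multiplied by $S$;
\item a signal at $q^-$ passes to $p^+$, for every port $p\neq q$, and is multiplied by $\langle u_p,u_q\rangle/\cos\alpha$, which lies in $[0,1]$ by \eqref{angles}.
\end{itemize}
Blocks and hubs record the incoming signals, and a source at a block or hub emits through all ports to which it is attached. Since $S^R=0$, every signal dies after crossing $R$ blocks. Hence $D$ is invertible. Its inverse $T$ is given by summing over all routes of the signals.

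Call two ports \emph{neighbours} if they have a common attached state. Distances, neighbourhoods $N^{+j}$ and components of sets of ports now refer to this relation. The components of $N$ correspond to the components of $\Gamma(N)$ that have edges. Put $L=2R+2t+4$, and let $M=M(d,\ell,t)$ bound the number of ports in a ball of radius $L+1$. We require $n_0\geq M$.

A \emph{wave} is a field $T(\eta\delta_s)$ with $\eta\in E$ and $s\in\Sigma$. Its routes stay within distance $2R$ of any port to which $s$ is attached. In a tree-like set, a route is a simple path of the forest. So each state is reached by at most one route, and $\|T(\eta\delta_s)\|_\infty\leq2\|\eta\|$.

For adjacent ports $p,q$, put $\beta=(1-\cos\alpha)/\cos\alpha$ and
\[W_{pq}=T(\lambda_{pq}\,\xi),\qquad\lambda_{pq}=(u_p-u_q)+\beta(\delta_{q^+}-\delta_{p^+}).\]
This is a sum of at most four waves, each of size $\lesssim1/\ell$. The second part of $\lambda_{pq}$ exactly cancels the signals that the first part emits through $p$ and $q$. So $W_{pq}$ vanishes at $p^\pm$ and $q^\pm$, and it is supported on the part of the forest lying between these two edges.

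For an admissible path $\kappa=(p_1,q_1,\dots,p_k,q_k)$, let $W_\kappa=\sum_iW_{p_iq_i}$. The summands are non-zero and have disjoint supports. Hence
\begin{equation}\label{Wbound}
0<\|W_\kappa\|_\infty\lesssim1/\ell,
\end{equation}
regardless of the length of $\kappa$.

\begin{defi}
An \emph{atom} is either a space $\{T(\eta\delta_s):\eta\in E\}$ with $s\in\Sigma$, or a line $\R W_\kappa$ with $\kappa$ admissible. A \emph{base} of the atom is, in the first case, one port to which $s$ is attached and, in the second case, the set of ports of $\kappa$. Its \emph{anchor} is a chosen port of the base.
\end{defi}

All fields in an atom are supported on states attached to ports within distance $L$ of the anchor. In particular, they are non-zero on at most $M$ blocks.

Let $\cS(\lambda)$ be the set of fields that belong to a sum of at most $\lambda$ atoms. It is a finite union of subspaces, and $\cS(\lambda)=\{0\}$ for $\lambda<1$. Define
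\[e(F,\lambda)=\min_{F'\in\cS(\lambda)}\|F-F'\|_\infty,\qquad\tn{F}^2=\sum_{m\geq0}2^{m/4}\,e(F,2^m-1)^2 .\]
Since $e(F+F',\lambda+\lambda')\leq e(F,\lambda)+e(F',\lambda')$, this is a quasi-norm with an absolute constant. Moreover, $\tn F\geq\|F\|_\infty$, and $\tn F\lesssim\lambda^{1/8}\|F\|_\infty$ for $F\in\cS(\lambda)$. For $f\colon V\to E$, put
\[[f]=\inf\big\{\|g\|_{16}+\tn F:f=g+F|_V\big\}.\]
This is again a quasi-norm with an absolute constant, and $[f]\geq\|f\|_\infty$.

\begin{prop}\label{type2}
If $n_0$ is large enough in terms of $d,\ell,t$, then $[\,\cdot\,]$ has type $2$ with an absolute constant.
\end{prop}

Granting this, we finish the proof of Proposition~\ref{step}.

\begin{proof}[Proof of \textup{(c)} and \textup{(d)}]
By Lemma~\ref{kalton}, there is a norm on $E^V$ that dominates $[\,\cdot\,]$ and is equivalent to it with an absolute constant. The resulting space $X'$ satisfies (d). Map the whole cloud of $x$ to
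\[f_x=T(\xi\delta_x)|_V .\]

Let $p\in x$ and $q\in y$ be adjacent ports. Let $F$ equal $\xi$ at $p^-$ and $q^+$, equal $-\xi$ at $p^+$ and $q^-$, and vanish elsewhere. From \eqref{system},
\[DF=\xi(\delta_x-\delta_y)-\lambda_{pq}\,\xi+(\xi-S\xi)(\delta_{p^-}-\delta_{q^-}).\]
Apply $T$ and restrict to $V$, where $F$ vanishes. We find that $f_x-f_y$ is the restriction of $W_{pq}$ plus two waves of size at most $2R^{-1/2}$.

Now sum this identity along an admissible path $\kappa$ joining two blocks $x$ and $y$. Then $f_x-f_y$ is the restriction of $W_\kappa$ plus at most $2t$ such waves. By \eqref{Wbound},
\[[f_x-f_y]\lesssim1/\ell+t^2R^{-1/2}=2/\ell .\]
Thus the map is $\eps$-Lipschitz on $G'$ once $\ell$ is a large absolute multiple of $1/\eps$. This is our choice of $\ell$.

No route returns to its origin, so $f_x(x)=\xi$. Neighbouring ports have $\pi_0$-images at distance at most $2$, so $f_y(x)=0$ if $d(\pi_0x,\pi_0y)>2L$. In that case $[f_x-f_y]\geq1$. In view of (b), this gives (c) after increasing $\rho$.
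\end{proof}

\subsection{Interpolation}\label{sec:interp}

A step function on the line is determined by one value on each step. The next lemma is the corresponding statement for sums of atoms, in a weighted form.

Let $N_0\subseteq N$ be sets of ports such that $N$ is tree-like, $N_0^{+L}\subseteq N$, and every component of $N$ contains exactly one component of $N_0$. Call an atom \emph{inner} if it has a base contained in $N_0$.

\begin{lem}\label{interp}
Let $\cU_k$ be finitely many spaces, each a sum of at most $\lambda$ inner atoms. Let $w_k\geq0$ with $\sum_kw_k\leq1$, and let $\delta>0$. Then there are a finite set $I$ and, for $i\in I$, a linear operator $P_i$ on fields, an integer $c_i$, and a set $\Sigma_i$ of at most three states, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the range of $P_i$ lies in a sum of $c_i$ inner atoms, and $\sum_ic_i\lesssim\lambda/\delta$;
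\item $\big\|\sum_{i\in I'}P_iF\big\|_\infty\lesssim\max\{\|F(s)\|:s\in\Sigma_i,\ i\in I'\}$ for all $F$ and all $I'\subseteq I$;
\item with $P=\sum_iP_i$, for every state $s$ the indices $k$ such that $PF(s)\neq F(s)$ for some $F\in\cU_k$ have total weight at most $3\delta$.
\end{enumerate}
\end{lem}

For a single space $\cU$ of weight $1$ and $\delta=1/4$, part (iii) says that $P$ is the identity on $\cU$.

\begin{proof}
All routes considered below stay in $N$, so they are simple paths in the forest $\Gamma=\Gamma(N)$. The edges $N_0$ span a subforest $\Gamma_0$, which is connected within each component of $\Gamma$ that it meets. Fix a base in $N_0$ for each given atom. It is a path in $\Gamma_0$, and we call its two extreme nodes the \emph{ends} of the atom. Give each node the total weight of those $k$ for which it is an end of an atom of $\cU_k$. These weights sum to at most $2\lambda$.

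\smallskip\noindent\emph{Marking.}
Root each tree of $\Gamma_0$. As long as possible, take a lowest node whose remaining subtree has weight greater than $\delta$, mark it, and discard that subtree. This marks at most $2\lambda/\delta$ nodes. Then mark the least common ancestors of all pairs of marked nodes, which at most doubles their number.

Call the components of $\Gamma$ minus the marked nodes \emph{regions}. Each region has weight at most $\delta$ and is joined to marked nodes by at most two edges. If there are two, and one of them leads to a marked cluster, mark also the block at its other endpoint. We have now marked $\lesssim\lambda/\delta$ nodes, all in $\Gamma_0$. Each region is of one of three kinds: \emph{isolated} (no edge to a marked node), \emph{pendant} (one such edge), or a \emph{corridor} (two such edges, both leading to marked blocks).

A port is \emph{main} if it joins a marked node to another marked node or to a corridor. There are $\lesssim\lambda/\delta$ main ports, all in $N_0$. The \emph{load} of a hub $h$ in a marked cluster is the total weight of the pendant regions whose connecting port $p$ has $u_p(h)\neq0$. The loads sum to at most $4\lambda$. Let $\Sigma_0$ consist of
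\begin{itemize}[label={--},leftmargin=8mm]
\item the states $p^\pm$ of the main ports;
\item the marked blocks;
\item the hubs in marked clusters that are attached to a main port or have load greater than $\delta$.
\end{itemize}
Then $\#\Sigma_0\lesssim\lambda/\delta$, and every state of $\Sigma_0$ is attached to a port of $N_0$. Call the other hubs of marked clusters \emph{light}.

The \emph{states of a region} are its blocks, the hubs of its clusters, the states $p^\pm$ of its internal edges and, if it is pendant, those of its connecting edge. If the source of a field vanishes on the states of a region, then on these states the field is the sum of the at most two waves entering the region. For a pendant region, in addition, no signal comes out, and the entering signal is determined by the second or fourth equation of \eqref{system}.

\smallskip\noindent\emph{Fields with sources in $\Sigma_0$.}
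Let $\cW$ be the space of fields whose source is supported in $\Sigma_0$, and let $\Psi\in\cW$. No signal of $\Psi$ comes out of a pendant region, so $\Psi$ vanishes at the light hubs. The signal entering a pendant region is therefore bounded by a constant times $\max_{\Sigma_0}\|\Psi\|$. The signals entering a corridor are values of $\Psi$ on $\Sigma_0$. Hence
\begin{equation}\label{maxp}
\|\Psi\|_\infty\lesssim\max_{s\in\Sigma_0}\|\Psi(s)\| .
\end{equation}
Counting dimensions, we see that restriction is an isomorphism from $\cW$ onto $E^{\Sigma_0}$.

The source of $\Psi$ depends sparsely on this restriction. At a block or hub of $\Sigma_0$, it involves the value there and the values on the incoming main ports. At a main port directed away from a marked node, it involves at most four values, by \eqref{system}. At a main port directed out of a corridor, it involves the value there and the signal entering at the other end. So the block matrix of the map $\Psi|_{\Sigma_0}\mapsto D\Psi$ has $\lesssim\lambda/\delta$ non-zero entries.

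For $s\in\Sigma_0$, let $P_sF\in\cW$ be the field equal to $F(s)$ at $s$ and to $0$ on the rest of $\Sigma_0$. Let $\Sigma_s=\{s\}$, and let $c_s$ be the number of non-zero entries in the column of $s$. Write $\Psi_F=\sum_sP_sF$.

\smallskip\noindent\emph{Corridors.}
Suppose that the path $\kappa$ that crosses a corridor between its two marked blocks is admissible. Then $W_\kappa$ is supported on the states of that corridor. Choose a state $s_\kappa$ at which $\|W_\kappa(s)\|$ is largest, and set
\[P_\kappa F=\frac{\langle(F-\Psi_F)(s_\kappa),W_\kappa(s_\kappa)\rangle}{\|W_\kappa(s_\kappa)\|^2}\,W_\kappa,\qquad c_\kappa=1 .\]
Let $\Sigma_\kappa$ consist of $s_\kappa$ and the two states entering the corridor. Then $\|P_\kappa F\|_\infty\lesssim\max_{\Sigma_\kappa}\|F\|$.

Let $I$ consist of $\Sigma_0$ and these paths $\kappa$. Property (i) is clear. Property (ii) follows from \eqref{maxp} and the disjointness of corridors.

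\smallskip\noindent\emph{Proof of \textup{(iii)}.}
Let $F\in\cU_k$. On $\Sigma_0$ we have $PF=F$, and at $p^\pm$ with $p\notin N$ both fields vanish. Three cases remain.

Let $h$ be a light hub, so that $PF(h)=0$. Discard those $k$ having an end in a pendant region counted in the load of $h$; their weight is at most $\delta$. An atom whose source meets $h$, or the states of one of these regions, has an end in one of them. So for the remaining $k$ we have $F(h)=0$.

Consider a pendant region. Discard those $k$ having an end in it, and those discarded for the at most two light hubs attached to its connecting port. Their weight is at most $3\delta$. For the remaining $k$, neither $F$ nor $\Psi_F$ has a source on the states of the region. The two fields agree at the marked block, or at the hubs, to which the region is connected. So they agree on the region, where also $PF=\Psi_F$. Isolated regions are treated in the same way, both fields being zero there.

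Finally, consider a corridor with crossing path $\kappa$, and discard those $k$ having an end in it. For the remaining $k$, an atom whose source meets the states of the corridor is given by an admissible path containing $\kappa$. If $\kappa$ is not admissible, there is no such atom; then $F$ and $\Psi_F$ agree on the corridor. Otherwise, for some $c\in\R$, the field $F-cW_\kappa$ has no source on the states of the corridor. It agrees with $\Psi_F$ on $\Sigma_0$, and hence on the corridor. Thus $P_\kappa F=cW_\kappa$, and $PF=F$ on the corridor.
\end{proof}

\subsection{Type 2}\label{sec:type2}

We now prove Proposition~\ref{type2}. The space $\ell^{16}(V;E)$ has type $2$ by \eqref{khin}. So it suffices to show that
\begin{equation}\label{goal}
\Ex\Big[\sum_k\sigma_kF_k|_V\Big]^2\lesssim1\qquad\text{whenever}\qquad\sum_k\tn{F_k}^2\leq1 .
\end{equation}
Components of high complexity, and components that are thinly spread, will be absorbed by $\ell^{16}$. What remains lives in a forest, where Lemma~\ref{interp} allows a chaining argument.

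\smallskip\noindent\emph{Step 1: bounding the complexity.}
Take differences of successive best approximations to write $F_k=\sum_{j\geq0}F_{k,j}$, with $F_{k,j}\in\cS(2^{j+2})$ and
\[\sum_j2^{j/4}\|F_{k,j}\|_\infty^2\lesssim\tn{F_k}^2 .\]
Fix an integer $J$ with $2^J\geq M$. The field $F_{k,j}$ is non-zero on at most $2^{j+2}M$ blocks, so
\[\big\|F_{k,j}|_V\big\|_{16}\lesssim2^{(J-j)/16}\,2^{j/8}\|F_{k,j}\|_\infty .\]
Hence $\sum_{j>J}F_{k,j}|_V$ has $\ell^{16}$-norm $\lesssim\tn{F_k}$, and these terms are handled by \eqref{khin}. After rescaling, we may therefore assume that $F_k=\sum_{j\leq J}F_{k,j}$ and that
\begin{equation}\label{aj}
\sum_{j\leq J}2^{j/4}a_j^2\leq1,\qquad\text{where}\quad a_j^2=\sum_k\|F_{k,j}\|_\infty^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: passing to a forest.}
Represent each $F_{k,j}$ using at most $2^{j+2}$ atoms, and put mass $\|F_{k,j}\|_\infty^2$ at the anchor of each of them. This defines a measure $\nu$ on $\Omega$ of total mass at most $\Lambda=2^{J+2}$. Choose $\tau>0$ with $(J+1)^8(2\tau)^7M\Lambda\leq1$.

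Let $B$ be the set of ports whose $(L+1)$-ball has measure greater than $\tau$. Then $\#B\leq M\Lambda/\tau$. Put $B_i=B^{+3Li}$. The number of components of $B_i$ does not increase with $i$, and the shells $B_{i+1}\setminus B_i$ are disjoint. So for some $i\leq(M+1)\Lambda/\tau+1$, the sets $B_i$ and $B_{i+1}$ have equally many components and $\nu(B_{i+1}\setminus B_i)\leq\tau$. Set
\[N_0=B_i^{+L},\qquad N=B_{i+1}.\]
The cardinality of $N$ is bounded in terms of $M$, $L$, $J$ and $\tau$, and hence in terms of $d,\ell,t$. \emph{We take $n_0$ to be at least this bound.} Then $N$ is tree-like, and the pair $N_0\subseteq N$ is as in Section~\ref{sec:interp}.

Split $F_{k,j}=F_{k,j}^{\mathrm{in}}+F_{k,j}^{\mathrm{out}}$ as follows. If some atom of $F_{k,j}$ is anchored in the shell $N\setminus B_i$, put $F_{k,j}^{\mathrm{in}}=0$. Otherwise, let $F_{k,j}^{\mathrm{in}}$ collect the atoms anchored in $B_i$, which are inner. In the latter case, the two parts have disjoint supports because the shell has width $3L$. So in both cases each part has supremum norm at most $\|F_{k,j}\|_\infty$.

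For every block $x$ we have
\[\sum_{k,j}\|F_{k,j}^{\mathrm{out}}(x)\|^2\leq2\tau .\]
Indeed, the pairs $(k,j)$ meeting the shell contribute at most $\tau$. If another pair contributes, then $x$ has a port $p$ within distance $L$ of an anchor outside $N$, so $p\notin B$. All atoms that are non-zero at $x$ are anchored in the $(L+1)$-ball about $p$, which has measure at most $\tau$.

The sum of the left-hand side over all $x$ is at most $M\Lambda$. Apply the first inequality of \eqref{khin} to the functions $\sum_jF^{\mathrm{out}}_{k,j}|_V$. It bounds the contribution of the outer parts by a constant times
\[(J+1)^{1/2}\big((2\tau)^7M\Lambda\big)^{1/16}\leq1 .\]
It remains to prove that $\Ex\tn Z^2\lesssim1$ for $Z=\sum_k\sigma_k\sum_jF_{k,j}^{\mathrm{in}}$.

\smallskip\noindent\emph{Step 3: chaining.}
Fix $j$ with $a_j>0$. For $i\geq0$, let $P^{j,i}$ be the operator $P$ of Lemma~\ref{interp} for the following data: the sums of atoms representing the fields $F^{\mathrm{in}}_{k,j}$, the weights $\|F_{k,j}\|_\infty^2/a_j^2$, and $\delta=2^{-i}$. Put $P^{j,-1}=0$.

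By (ii), these operators are uniformly bounded in the supremum norm. By (iii), $P^{j,i}F^{\mathrm{in}}_{k,j}=F^{\mathrm{in}}_{k,j}$ for large $i$. Hence $F_{k,j}^{\mathrm{in}}$ is the finite sum of the fields
\[F_{k,j,i}=(P^{j,i}-P^{j,i-1})F_{k,j}^{\mathrm{in}} .\]
For fixed $j$ and $i$, these fields lie in one sum of $\lesssim2^{j+i}$ inner atoms, by (i). By (iii), they satisfy
\[\sum_k\|F_{k,j,i}(s)\|^2\lesssim2^{-i}a_j^2\qquad(s\in\Sigma).\]

For $u\geq0$, put
\[Z_u=\sum_k\sigma_k\sum_{j+2i=u}F_{k,j,i},\qquad b_u=\sum_{j+2i=u}2^{-i/2}a_j .\]
Then $Z=\sum_uZ_u$ and $\Ex\|Z_u(s)\|^2\lesssim b_u^2$ for every $s$. Moreover, $Z_u$ lies in a non-random sum $\cU_u$ of at most $2^{u+u_0}$ inner atoms, where $u_0$ is an absolute integer. Since $2^{u/8}b_u=\sum_{j+2i=u}2^{-i/4}\,2^{j/8}a_j$, Minkowski's inequality and \eqref{aj} give
\begin{equation}\label{bu}
\sum_u2^{u/4}b_u^2\lesssim1 .
\end{equation}

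\smallskip\noindent\emph{Step 4: removing large values.}
Apply Lemma~\ref{interp} to the single space $\cU_u$. It gives $Z_u=\sum_iP_iZ_u$ with $\sum_ic_i\lesssim2^u$. Put
\[Y_i=\max_{s\in\Sigma_i}\|Z_u(s)\|,\qquad\Theta_u=\Big(2^{-u}\sum_ic_iY_i^{32}\Big)^{1/32}.\]
The Khintchine--Kahane inequality gives $\Ex\,\Theta_u^2\lesssim b_u^2$.

For $\lambda>0$, the indices with $Y_i>\Theta_u(2^u/\lambda)^{1/32}$ satisfy $\sum c_i\leq\lambda$. Subtract the corresponding terms $P_iZ_u$ and apply (ii) to the rest. This gives
\begin{equation}\label{tail}
e(Z_u,\lambda)\lesssim\Theta_u\,(2^u/\lambda)^{1/32}.
\end{equation}

Fix $m\geq0$. The fields $Z_u$ with $u\leq m-u_0-2$ use fewer than $2^{m-1}$ atoms in total. For each $u\geq m-u_0-1$, apply \eqref{tail} with $\lambda=2^{2m-u-u_0-3}$. These values of $\lambda$ sum to at most $2^{m-1}$. So fewer than $2^m$ atoms are used altogether, and
\[2^{m/8}\,e(Z,2^m-1)\lesssim\sum_{u\geq m-u_0-1}2^{-(u-m)/16}\,2^{u/8}\,\Theta_u .\]
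By Minkowski's inequality and \eqref{bu},
\[\Ex\tn Z^2\lesssim\sum_u2^{u/4}\,\Ex\,\Theta_u^2\lesssim1 .\]
This proves \eqref{goal}, and with it Propositions~\ref{type2} and~\ref{step}.\qed

\subsection{Remarks}

\noindent1. The constants were chosen in the following order: $\ell$ and $t$; then $R$, $L$, $M$, $J$ and $\tau$; then $n_0$; and finally $K$. None of them depends on $G$. The order matters because $\Omega$ retains cycles far shorter than $n_0$. These cycles carry the Poincar\'e inequality. They do no harm in Lemma~\ref{interp}, because they collapse inside clusters and each port sees at most two hubs.

\smallskip\noindent2. We showed that $(G_n)$ is an expander with respect to every tame space. Since it embeds coarsely into $X$, we reach the following conclusion.

\begin{cor}
There is a reflexive Banach space of type $2$ that does not have finite metric Markov cotype.
\end{cor}

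A subspace of $\ell^1$ without finite metric Markov cotype was given in \cite{MN3}, using an idea of Kalton.

\smallskip\noindent3. Expansion with respect to a Banach space is a quasi-isometry invariant of bounded degree graphs \cite{Saw}, and so is coarse embeddability. Replacing vertices by cycles, we may therefore take the graphs in Theorem~\ref{main} to be $3$-regular.

\smallskip\noindent4. We do not know whether such graphs can be found among the finite quotients of a fixed group, or among the levels of a warped cone.

\end{document}
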